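\documentclass[12pt]{amsart}
\usepackage{a4wide,times}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title[The boundary of the Mandelbrot set for linear maps]{The boundary of the Mandelbrot set for pairs of linear maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a nonzero point $z$ of the open unit disc, the maps $v\mapsto zv$ and $v\mapsto zv+1$ have the attractor
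$$\Lambda_z=\Big\{\sum_{n=0}^{\infty}\epsilon_nz^n:\epsilon_n\in\{0,1\}\Big\}.$$
The set $\M$ of parameters for which $\Lambda_z$ is connected was introduced by Barnsley and Harrington in 1985 as a linear analogue of the Mandelbrot set. It is also the set of zeros in the disc of the power series $1+\sum_{n\geq1}a_nx^n$ with $a_n\in\{-1,0,1\}$.

We prove that the boundary of $\M$ has zero area, and in fact has upper box dimension strictly less than $2$. This contrasts with Shishikura's theorem for the quadratic Mandelbrot set.

We also prove that every nondegenerate continuum in $\partial\M$ that does not lie in the real axis has Hausdorff dimension strictly greater than $1$. Thus, near each of its non-real points, $\partial\M$ has dimension strictly between $1$ and $2$.
\end{abstract}

\maketitle

\section{Introduction}
The Mandelbrot set is the set of parameters $c$ for which the Julia set of $v\mapsto v^2+c$ is connected. Two basic questions about it concern the size of its boundary. Shishikura \cite{Shi} proved that this boundary has Hausdorff dimension $2$, and deciding whether it has positive area is a famous problem of complex dynamics.

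Barnsley and Harrington \cite{BH} introduced the corresponding connectedness locus for a pair of linear contractions of the plane. Pictures of this set suggest a boundary that is irregular at every scale. We address the following question:
$$\textrm{Does this boundary have zero area, and is its dimension an integer?}$$
To the best of our knowledge, neither part has been answered before, and no bounds on the dimension were known other than the trivial bounds $1$ and $2$. We first recall the definitions.

\subsection{Pairs of linear maps}
Let $\D$ be the open unit disc. For $z\in\D\setminus\{0\}$ the set
$$\Lambda_z:=\Big\{\sum_{n=0}^{\infty}\epsilon_nz^n:\epsilon_n\in\{0,1\}\Big\}$$
is the union of $z\Lambda_z$ and $1+z\Lambda_z$. It is connected if these two sets meet, and is a Cantor set otherwise \cite{BH,Hata}. Put
$$\B:=\Big\{f(x)=\sum_{n=0}^{\infty}a_nx^n: a_0=1,\ a_n\in\{-1,0,1\}\Big\},$$
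with the product topology. The \emph{Mandelbrot set for pairs of linear maps} is
\begin{align*}
\M:&=\{z\in\D\setminus\{0\}:\Lambda_z\textrm{ is connected}\}\\
&=\{z\in\D: f(z)=0\textrm{ for some }f\in\B\}.
\end{align*}
It is closed in $\D$ and symmetric about the real axis. We always take its boundary relative to $\D$. It is known \cite{Bou1,SX} that
\begin{equation}\label{annulus}
\{2^{-1/2}\leq|z|<1\}\subseteq\M\subseteq\{1/2\leq |z|<1\},
\end{equation}
so every $z\in\partial\M$ satisfies $1/2\leq|z|\leq2^{-1/2}$.

The closest earlier result to ours is the following theorem of Calegari, Koch and Walker \cite{CKW}, which proved a conjecture of Bandt \cite{Ban}.

\begin{thm}[\cite{CKW}]\label{CKW theorem}
Every non-real point of $\M$ is a limit of interior points of $\M$.
\end{thm}

Theorem \ref{CKW theorem} is a topological statement, and does not rule out a boundary of positive area. Our main result does so, with a power saving. We write $\lambda$ for planar Lebesgue measure.

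\begin{thm}\label{upper theorem}
There exist $c,C>0$ such that
$$\lambda\big(\{z:\dist(z,\partial\M)\leq\epsilon\}\big)\leq C\epsilon^{c}$$
for all $\epsilon\in(0,1)$. In particular, $\partial\M$ has zero area and upper box dimension at most $2-c$.
\end{thm}

So almost every parameter has a neighbourhood in which either all the attractors are connected or all are Cantor sets. The theorem also controls the natural outer approximations of $\M$. For $f\in\B$ write $f_n(x):=\sum_{j<n}a_jx^j$, and let
$$\M_n:=\Big\{z\in\D:|f_n(z)|\leq\frac{|z|^n}{1-|z|}\textrm{ for some }f\in\B\Big\}.$$
These sets decrease to $\M$.

\begin{cor}\label{area cor}
There exist $c,C>0$ such that $\lambda(\M_n\setminus\M)\leq Ce^{-cn}$ for all $n\geq1$.
\end{cor}

Our second theorem goes in the opposite direction. By a \emph{continuum} we mean a compact connected set with more than one point.

\begin{thm}\label{lower theorem}
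If $K\subseteq\partial\M$ is a continuum and $K\not\subseteq\R$, then $\dim_HK>1$.
\end{thm}

In particular, every rectifiable arc in $\partial\M$ lies in the real axis. Together the two theorems give the following.

\begin{cor}\label{local cor}
If $V$ is an open set that meets $\partial\M\setminus\R$, then
$$1<\dim_H(\partial\M\cap V)\leq\overline{\dim}_B\,\partial\M<2.$$
\end{cor}

\begin{remark}
The real axis has to be excluded from these lower bounds. Near $\pm1/2$ the set $\M$ consists only of real segments \cite{BH}.
\end{remark}

Section 2 contains the proofs of Theorem \ref{upper theorem} and Corollary \ref{area cor}. Section 3 contains those of Theorem \ref{lower theorem} and Corollary \ref{local cor}.

We end the introduction with an account of related work and of the ideas we take from it. Bousch \cite{Bou1,Bou2} proved that $\M$ is connected and locally connected. Bandt \cite{Ban} showed that it has a hole besides the one containing the origin, and Calegari, Koch and Walker \cite{CKW} showed that it has infinitely many. Solomyak and Xu \cite{SX} proved Bandt's conjecture near the imaginary axis. Solomyak \cite{Sol} proved that $\M$ is asymptotically self-similar at certain algebraic points, using a rescaling of the parameter plane that we also use.

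We obtain interior points from a variant of the \emph{traps} of \cite{CKW}. Their idea is that if two small copies of the attractor cross, then the gap between its two halves is bounded by a fraction of itself, and so vanishes. We need two further properties of traps. For the upper bound they must be uniform as $z$ approaches the real axis, where $\Lambda_z$ collapses onto a line. Here we pass to a self-affine limit with a Jordan block, which also appears in \cite{SS} and \cite{CKW}. For the lower bound they must occur on every line through the interior of the convex hull of $\Lambda_z-\Lambda_z$. This lets us show that a nearly straight part of $\partial\M$ determines most of a block of coefficients of $f$. A counting argument then shows that straight parts cannot be too frequent. The passage from non-straightness to dimension follows an idea of Bishop and Jones \cite{BJ}, of which Graczyk, Jones and Mihalache \cite{GJM} gave an averaged form. We prove the version we need directly.

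\section{Proof of Theorem \ref{upper theorem}}
\subsection{Normalisation near the real axis}
For $z=x+iy$ with $|z|\leq3/4$ and $y\geq0$, let
$$T_z:=\begin{pmatrix}x&-y^2\\1&x\end{pmatrix},\qquad e:=\begin{pmatrix}1\\0\end{pmatrix}.$$
When $y>0$, define $J_z:\mathbb{C}\to\R^2$ by $J_z(\zeta):=(\re\zeta,\,y^{-1}\im\zeta)$. In these coordinates multiplication by a complex number $\zeta$ has the matrix
\begin{equation}\label{multiplication}
\begin{pmatrix}\re\zeta&-y\im\zeta\\ y^{-1}\im\zeta&\re\zeta\end{pmatrix}.
\end{equation}
For $\zeta=z$ this is $T_z$. Since $|\im z^n|\leq n|z|^{n-1}y$, we obtain
\begin{equation}\label{contraction}
\|T_z^n\|=O\big((n+1)(3/4)^n\big)
\end{equation}
uniformly in $z$, and by continuity this includes $y=0$. For $f\in\B$ we have $f(T_z)e=J_z(f(z))$ if $y>0$, and $f(T_z)e=(f(x),f'(x))$ if $y=0$. We will work with the compact set
$$\X:=\{(w,f):|w|\leq2^{-1/2},\ \im w\geq0,\ f\in\B,\ f(T_w)e=0\}.$$
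It records the non-real zeros and the real multiple zeros. For $(w,f)\in\X$ we can write
$$f(x)=(x-w)(x-\overline{w})g(x),$$
where $g$ is holomorphic in $\D$ and has real coefficients. The next lemma is a transversality statement. Estimates of this type are due to Beaucoup, Borwein, Boyd and Pinner \cite{BBBP}.

\begin{lemma}\label{transversality}
The matrices $g(T_w)$ and $g(T_w)^{-1}$ are bounded uniformly over $\X$. In particular, $f'(w)=2i(\im w)g(w)$ has modulus comparable to $\im w$.
\end{lemma}
\begin{proof}
The matrix $g(T_w)$ depends continuously on $(w,f)\in\X$ and has determinant $|g(w)|^2$. So it suffices to show that $g(w)\neq0$. Suppose that $g(w)=0$.

If $w$ is not real, then $f$ has four zeros of modulus $|w|$, counted with multiplicity. Jensen's formula and Parseval's identity on the circle of radius $\rho=2/\sqrt5$ give $(\rho/|w|)^4\leq(1-\rho^2)^{-1/2}$. Hence $|w|^4\geq16/(25\sqrt5)>1/4$, a contradiction.

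If $w$ is real, then it is a zero of $f$ of order at least three, so $\sum_{n\geq0}a_n(n-3)(n-8)w^n=0$. The first term equals $24$, whereas
$$\sum_{n=1}^{\infty}|(n-3)(n-8)|\,2^{-n/2}=21.64\ldots.$$
This is again a contradiction.
\end{proof}

\subsection{Paths and traps}
Let $\sigma$ be the shift on sequences $\xi=(\xi_n)_{n\geq0}$ of zeros and ones, and let $\xi|_m$ be the word formed by the first $m$ terms of $\xi$. Put $\pi_z(\xi):=\sum_n\xi_nT_z^ne$, and let $A_z$ be the image of $\pi_z$. Thus $A_z=J_z(\Lambda_z)$ when $\im z>0$. Write $S_i(v):=T_zv+ie$ for $i\in\{0,1\}$, and $S_u$ for the composition associated with a word $u$. We call $S_u(A_z)$ a \emph{piece} of level $|u|$.

Given $f\in\B$, define $c^1:=(\max(a_n,0))_{n\geq0}$ and $c^0:=(\max(-a_n,0))_{n\geq0}$. Then $c^i$ begins with $i$, and
$$\pi_z(c^1)-\pi_z(c^0)=f(T_z)e.$$
We join points of $A_z$ by the usual recursive construction (compare \cite{Hata,Bou2}), always passing between the two halves at these two points. Let $\gamma^0_{\xi,\eta}:[0,1]\to\R^2$ be the segment from $\pi_z(\xi)$ to $\pi_z(\eta)$. If $\xi_0=\eta_0=i$, let $\gamma^{m+1}_{\xi,\eta}:=S_i\circ\gamma^m_{\sigma\xi,\sigma\eta}$. If $\xi_0=i\neq j=\eta_0$, let $\gamma^{m+1}_{\xi,\eta}$ traverse, on successive thirds of $[0,1]$,
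$$S_i\circ\gamma^m_{\sigma\xi,\sigma c^i},\qquad\textrm{the segment from }\pi_z(c^i)\textrm{ to }\pi_z(c^j),\qquad S_j\circ\gamma^m_{\sigma c^j,\sigma\eta}.$$

The path $\gamma^m_{\xi,\eta}$ consists of chords of level $m$ pieces, joined by segments that we call \emph{bridges}. Each bridge has its endpoints in $A_z$, and they differ by $\pm T_z^kf(T_z)e$ for some $k<m$. Later stages keep the bridges, and alter each chord only within the convex hull of its piece. By (\ref{contraction}) the paths converge, uniformly in all the data, to a path $\gamma_{\xi,\eta}$. We call it a \emph{$(z,f)$-path}. These paths have the following properties.
\begin{itemize}
\item[(P1)] Every point of a $(z,f)$-path is within $C_0|f(T_z)e|$ of $A_z$, where $C_0$ is an absolute constant.
\item[(P2)] For fixed $\xi$ and $\eta$, the path depends continuously on $(z,f)$ in the uniform norm.
\item[(P3)] If $(z,f)\in\X$, then any two points of a piece are joined by a $(z,f)$-path within that piece.
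\end{itemize}
Property (P1) holds because every point of the path lies in $A_z$ or on a bridge. For (P2), note that the subdivision of $[0,1]$ at stage $m$ depends only on the first $m$ terms of $\xi$, $\eta$ and $f$, and that the vertices vary continuously. For (P3), note that the bridges are then points, and choose $\xi$ and $\eta$ beginning with the word of the piece.

\begin{lemma}\label{null paths}
If $(z,f)\in\X$, then the image of every $(z,f)$-path has zero area.
\end{lemma}
\begin{proof}
Define trees $G_m$ on the words of length $m$ as follows. The tree $G_0$ is a single vertex, and $G_{m+1}$ consists of the copies $0G_m$ and $1G_m$ together with an edge from $c^0|_{m+1}$ to $c^1|_{m+1}$. The pieces used by $\gamma^m_{\xi,\eta}$ are the vertices of a simple path in $G_m$.

Suppose that every $G_m$ is itself a simple path. For $m\geq1$ its two ends begin with different letters, and each of $(\sigma c^0)|_m$ and $(\sigma c^1)|_m$ is an end. If $\sigma c^0$ and $\sigma c^1$ begin with the same letter, then they are equal and $f=1$. Otherwise they give the two ends for every $m$. The ends of $G_{m+1}$ are then $0(\sigma c^1)|_m$ and $1(\sigma c^0)|_m$, so
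$$\{\sigma c^0,\sigma c^1\}=\{0\,\sigma c^1,\,1\,\sigma c^0\}.$$
The two solutions give $f=(1-2x)/(1-x)$ and $f=(1+2x)/(1+x)$. None of these three functions has a non-real or multiple zero, contrary to $(z,f)\in\X$.

So for some $m$, every simple path in $G_m$ has at most $2^m-1$ vertices. By the recursion, a $(z,f)$-path is covered by $(2^m-1)^k$ pieces of level $mk$. Each has area $O(2^{-mk})$, since $\det T_z=|z|^2\leq1/2$. Now let $k\to\infty$.
\end{proof}

Let $(z,f)\in\X$. We call $v\in\R^2$ a \emph{crossing vector} for $(z,f)$ if there are $(z,f)$-paths $\alpha$ and $\beta$ such that the restriction of
$$F(s,t):=\alpha(s)-\beta(t)$$
to the boundary of $[0,1]^2$ avoids $v$ and has nonzero winding number about $v$.

\begin{lemma}\label{crossing exists}
Every $(z,f)\in\X$ has a crossing vector.
\end{lemma}
\begin{proof}
Let $\alpha$ and $\beta$ be $(z,f)$-paths from $0$ to the linearly independent vectors $e$ and $T_ze$. Extend them to $\R$ by $\alpha(s+1)=\alpha(s)+e$ and $\beta(t+1)=\beta(t)+T_ze$. By Lemma \ref{null paths} we can choose $v$ outside the image under $F$ of the grid $(\mathbb{Z}\times\R)\cup(\R\times\mathbb{Z})$. The map $F$ is at bounded distance from a linear isomorphism, so on the boundary of a large square it has winding number $\pm1$ about $v$. By additivity, some unit square of the grid gives a nonzero winding number. The restriction of $F$ to that square is a translate of its restriction to $[0,1]^2$, so a translate of $v$ is a crossing vector.
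\end{proof}

For $f\in\B$ and $n\geq1$ define
$$\Psi_{f,n}(z):=-z^{-n}f_n(z).$$
The following is our version of the trap argument of \cite{CKW}.

\begin{lemma}\label{trap}
Let $v_0$ be a crossing vector for $(z_0,f^*)\in\X$. There exist $\eta>0$ and $n_0$ with the following property. If $f\in\B$ has the same first $n_0$ coefficients as $f^*$, and
$$n\geq n_0,\qquad\im z>0,\qquad|z-z_0|<\eta,\qquad|J_z(\Psi_{f,n}(z))-v_0|<\eta,$$
then $z$ is an interior point of $\M$.
\end{lemma}
\begin{proof}
The conditions on $z$ are open, so it suffices to show that $z\in\M$. Among the $\tilde f\in\B$ with $\tilde f_n=f_n$, choose one that minimises $d:=|\tilde f(T_z)e|$. Put $v:=J_z(\Psi_{f,n}(z))$.

Let $\alpha,\beta$ be the paths in the definition of $v_0$, and let $\tilde\alpha,\tilde\beta$ be the $(z,\tilde f)$-paths with the same end sequences. If $\eta$ is small and $n_0$ is large, then by (P2) the map $\tilde\alpha(s)-\tilde\beta(t)$ has nonzero winding number about $v$ on the boundary of the square. It therefore takes the value $v$. By (P1) there is a power series $h$, with all coefficients in $\{-1,0,1\}$, such that $|h(T_z)e-v|\leq2C_0d$. The series $f_n+x^nh$ competes in the minimisation, so
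$$d\leq|T_z^n(h(T_z)e-v)|\leq2C_0\|T_z^n\|\,d.$$
For $n_0$ large, (\ref{contraction}) forces $d=0$.
\end{proof}

\subsection{Completion of the proof}
For $w$ with $y=\im w>0$, define a norm on $\mathbb{C}$, viewed as a real vector space, by
$$N_{n,w}(\zeta):=|J_w(2iyw^{-n}\zeta)|.$$
Its balls are ellipses, which become very thin as $y\to0$. The constants in the next proposition do not depend on $y$.

\begin{prop}\label{porosity}
There exist $0<r<1<R$ and $n_1$ with the following property. Let $w\in\M$, $|w|\leq2^{-1/2}$, $n\geq n_1$ and $\im w\geq2^{-n/10}$. Then the $N_{n,w}$-ball of radius $R$ about $w$ contains an $N_{n,w}$-ball of radius $r$ that lies in the interior of $\M$.
\end{prop}
\begin{proof}
Apply Lemmas \ref{crossing exists} and \ref{trap} at each point of $\X$ and pass to a finite cover. We obtain $\eta>0$, $n_0$ and a finite set of vectors with the following property. For each $(w,f)\in\X$ one of these vectors $v_0$ is such that $z$ is interior to $\M$ whenever $n\geq n_0$, $\im z>0$, $|z-w|<\eta$ and $|J_z(\Psi_{f,n}(z))-v_0|<\eta$.

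Choose $f\in\B$ with $f(w)=0$. Put $y:=\im w$ and $t_n(z):=\sum_{j\geq0}a_{n+j}z^j$, so that $\Psi_{f,n}(z)=t_n(z)-z^{-n}f(z)$. If $N_{n,w}(z-w)\leq R$, then $|z-w|\leq R|w|^n/(2y)$. Taylor's formula gives
\begin{equation}\label{expansion}
\Psi_{f,n}(z)=t_n(w)-w^{-n}f'(w)(z-w)+O_R(n|w|^ny^{-2}).
\end{equation}
Applying $J_w$ multiplies the error by at most $1/y$, and $J_zJ_w^{-1}=I+O_R(|w|^ny^{-2})$. Since $|w|^ny^{-3}\leq2^{-n/5}$, it follows that
$$J_z(\Psi_{f,n}(z))=t_n(T_w)e-g(T_w)\,J_w\big(2iyw^{-n}(z-w)\big)+O_R(n2^{-n/5}).$$
The vector $t_n(T_w)e$ is bounded by (\ref{contraction}). By Lemma \ref{transversality}, the main term is an affine function of $z$ that is uniformly bi-Lipschitz from $N_{n,w}$ to the Euclidean norm. So for suitable constants $r$ and $R$, the preimage of the disc $B(v_0,\eta/2)$ lies in the ball of radius $R$ about $w$ and contains a ball of radius $r$. For $n$ large the error is less than $\eta/2$, and also $|z-w|<\eta$ and $\im z>0$.
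\end{proof}

\begin{proof}[Proof of Theorem \ref{upper theorem}]
By (\ref{contraction}) we can fix $j$ with $\|T_z^j\|\leq r/(8R)$ for all $z$. Let $n$ be large, and let $w_0\in\partial\M$ satisfy $\im w_0\geq2^{1-n/10}$. Let $\Delta$ be the disc of radius $2^{-n/5}$ about $w_0$, and write $N_k:=N_{k,w_0}$. For $w\in\Delta$ and $n\leq k\leq2n$ we have
$$(w_0/w)^k=1+O(n2^{-n/5}),\qquad\im w/\im w_0=1+O(2^{-n/10}).$$
By (\ref{multiplication}) it follows that $\frac12N_k\leq N_{k,w}\leq2N_k$. The choice of $j$ also gives
\begin{equation}\label{nested}
N_k\leq\frac{r}{8R}N_{k+j}.
\end{equation}

Put $X:=\partial\M\cap\Delta$ and $U_k:=X+\{\zeta:N_k(\zeta)<2R\}$. Then $U_{k+j}\subseteq U_k$. For $n\leq k\leq 2n$, take a maximal subset of $X$ that is $4R$-separated with respect to $N_k$. The open $N_k$-balls of radius $2R$ about its points are disjoint subsets of $U_k$, and those of radius $6R$ cover $U_k$. By Proposition \ref{porosity}, each ball of radius $2R$ contains a ball of radius $r/2$ that misses $\partial\M$. By (\ref{nested}) the concentric ball of radius $r/4$ misses $U_{k+j}$. Therefore
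$$\lambda(U_{k+j})\leq\Big(1-\Big(\frac{r}{24R}\Big)^2\Big)\lambda(U_k).$$

The set $U_n$ lies within $O(2^{-2n/5})$ of $\Delta$, so $\lambda(U_n)\leq4\lambda(\Delta)$. For $k\leq2n$ we have $N_k(\zeta)\leq2\cdot4^n|\zeta|$, so $U_k$ contains the $4^{-n}$-neighbourhood of $X$. Iterating $\lfloor n/j\rfloor$ times, we see that this neighbourhood has area $O(e^{-c_1n}\lambda(\Delta))$, where $c_1>0$ is an absolute constant.

The part of $\partial\M$ above height $2^{1-n/10}$ is covered by $O(2^{2n/5})$ such discs, and the lower half-plane is symmetric. The remaining part lies in a strip of width $O(2^{-n/10})$. So the $4^{-n}$-neighbourhood of $\partial\M$ has area $O(e^{-c_1n}+2^{-n/10})$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{area cor}]
By Jensen's formula there is an $N$ such that each $f\in\B$ has at most $N$ zeros in $|x|\leq4/5$. Dividing out these zeros and applying Harnack's inequality gives
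$$|f(z)|\geq c_2\dist(z,\M)^N\qquad(|z|\leq2^{-1/2}),$$
with $c_2>0$ independent of $f$. If $z\in\M_n\setminus\M$, then $|z|<2^{-1/2}$ by (\ref{annulus}), and $|f_n(z)|=O(2^{-n/2})$ for some polynomial $f_n\in\B$. So $z$ is within $O(2^{-n/(2N)})$ of $\partial\M$, and Theorem \ref{upper theorem} applies.
\end{proof}

\section{The lower bound and continua in the boundary}
In this section the parameter stays away from the real axis. We use $J_z$ to identify $\R^2$ with $\mathbb{C}$ and $A_z$ with $\Lambda_z$, so that crossing vectors are complex numbers.

\subsection{Straight parts of the boundary}
We first strengthen Lemma \ref{crossing exists}.

\begin{lemma}\label{lines}
Let $(z,f)\in\X$ with $\im z>0$, and let $|\omega|=1$. Put
$$H(v):=\re(\omega v),\qquad h:=\sum_{j=0}^{\infty}|H(z^j)|.$$
If $|b|<h$, then the line $\{H=b\}$ contains a crossing vector for $(z,f)$.
\end{lemma}
\begin{proof}
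Each piece of $\Lambda:=\Lambda_z$ is connected and is not contained in a line, so its image under $H$ is a nondegenerate interval. We claim that each piece contains two disjoint pieces whose images have overlapping interiors. After changing $\omega$, it is enough to prove this for $\Lambda$ itself.

Suppose the claim fails, and that $P\neq Q$ are points of $\Lambda$ with $H(P)=H(Q)=a$. At a sufficiently deep level, the pieces containing $P$ are disjoint from those containing $Q$. So, after possibly exchanging $P$ and $Q$, a neighbourhood of $P$ in $\Lambda$ lies in $\{H\leq a\}$ and a neighbourhood of $Q$ lies in $\{H\geq a\}$. There is no third point with $H=a$, since its small pieces would have to lie on both sides. Then $\{H<a\}\cup\{P\}$ and $\{H>a\}\cup\{Q\}$ disconnect $\Lambda$, which is impossible. Hence $H$ maps $\Lambda$ homeomorphically onto an interval. Multiplication by $z$ induces a strictly monotone map of this interval into itself, so multiplication by $z^2$ induces an increasing one. Applying this to the points $0$ and $1$ shows that the numbers $H(z^{2k})$ are all nonzero and have the same sign. This is impossible because $z^2$ is not a positive real number. The claim follows.

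Write $H(\Lambda)=[m,m+h]$, and let $\beta$ be a $(z,f)$-path with $H(\beta(0))=m$ and $H(\beta(1))=m+h$. Since $|b|<h$, there is a piece $\Lambda'$ with
$$H(\Lambda')\subseteq(b+m,\,b+m+h).$$
By the claim, there is an interval of values $a$ for which $\{H=a\}$ contains two distinct points $P,Q$ of $\Lambda'$. By Lemma \ref{null paths} and Fubini's theorem, we may choose $a$ so that $\beta$ meets the line $\{H=a-b\}$ in a set of zero length. Let $\alpha$ be a $(z,f)$-path in $\Lambda'$ from $P$ to $Q$, extended to $\R$ by $\alpha(s+1)=\alpha(s)+Q-P$.

Let $F(s,t)=\alpha(s)-\beta(t)$. By the choice of $a$ there is a point $v\in\{H=b\}$ outside $F(\mathbb{Z}\times[0,1])$. For all $s$ we have $H(F(s,0))>b>H(F(s,1))$. For a large integer $k$, the sides $s=\pm k$ of the rectangle $[-k,k]\times[0,1]$ are mapped far from $v$ in the directions $\pm(Q-P)$. So the boundary of this rectangle gives winding number $\pm1$ about $v$. As in Lemma \ref{crossing exists}, some point of $v+\mathbb{Z}(Q-P)$ is a crossing vector, and it lies on $\{H=b\}$.
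\end{proof}

It follows that where $\partial\M$ is nearly straight, most coefficients of $f$ are forced.

\begin{prop}\label{flat}
Let $z_0\in\partial\M$ with $\im z_0>0$, and let $\kappa>0$. There exists $L\geq1$ with the following property. Let $w\in\partial\M$ with $|w-z_0|\leq1/L$, let $f\in\B$ with $f(w)=0$, and let $|u|=1$. Let $I$ be an interval of integers, all at least $L$. Suppose that for each $n\in I$, every point of the segment
$$w+u|w|^n[-L,L]$$
is within $|w|^n/L$ of $\partial\M$. Then for one of the two numbers $\omega=\pm i\,\overline{uf'(w)}/|f'(w)|$ we have
$$a_n=\sgn\re(\omega w^n)\quad\textrm{whenever }n\in I\textrm{ and }|\re(\omega w^n)|>\kappa|w|^n.$$
\end{prop}
\begin{proof}
As $z_0$ is not real, after decreasing $\kappa$ we may assume that
\begin{equation}\label{two terms}
\max\big(|\re(\omega'w)|,|\re(\omega'w^2)|\big)>\kappa
\end{equation}
for all $|\omega'|=1$ and all $w$ near $z_0$. Take either sign for $\omega$, and put $\omega_n:=\omega w^n/|w|^n$. We claim that if $L$ is large, then for every $n\in I$,
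\begin{equation}\label{extremal}
\sum_{j=0}^{\infty}|\re(\omega_nw^j)|-|\re(\omega_nt_n(w))|\leq\kappa.
\end{equation}

If not, take counterexamples with $L\to\infty$, so that $w\to z_0$ and $n\to\infty$. Along a subsequence,
$$f\to f^*,\qquad\omega_n\to\omega^*,\qquad t_n(w)\to t,\qquad-w^{-n}f'(w)u|w|^n\to d.$$
Then $(z_0,f^*)\in\X$ and $\re(\omega^*d)=0$, and $d\neq0$ by Lemma \ref{transversality}. The failure of (\ref{extremal}) gives $|\re(\omega^*t)|<\sum_j|\re(\omega^*z_0^j)|$. By Lemma \ref{lines}, $t+sd$ is a crossing vector for $(z_0,f^*)$ for some $s\in\R$. Once $L\geq|s|$, the hypothesis provides $z\in\partial\M$ within $|w|^n/L$ of $w+su|w|^n$. By (\ref{expansion}) we have $\Psi_{f,n}(z)\to t+sd$. Lemma \ref{trap} now shows that $z$ is eventually an interior point of $\M$. This contradiction proves (\ref{extremal}).

Choose $s_n\in\{-1,1\}$ with $s_n\re(\omega_nt_n(w))\geq0$. The left-hand side of (\ref{extremal}) is the sum of the nonnegative terms
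$$|\re(\omega_nw^j)|-s_na_{n+j}\re(\omega_nw^j).$$
Hence $a_{n+j}=s_n\sgn\re(\omega_nw^j)$ whenever $|\re(\omega_nw^j)|>\kappa$. Suppose $n,n+1\in I$. By (\ref{two terms}) this applies to $(n,j)$ for some $j\in\{1,2\}$. Since $\omega_{n+1}w^{j-1}=\omega_nw^j/|w|$, it also applies to $(n+1,j-1)$, and so $s_{n+1}=s_n$. Thus $s_n$ is constant on $I$. Absorb this sign into $\omega$ and take $j=0$.
\end{proof}

\begin{lemma}\label{irrational}
Every continuum $K\subseteq\partial\M\cap\{\im z>0\}$ contains a point whose argument is an irrational multiple of $\pi$.
\end{lemma}
\begin{proof}
Otherwise $K$ is a segment of a ray of argument $\theta=\pi a/b$, with $a,b$ coprime and $b\geq2$. Let $w$ be a point of $K$ other than an endpoint, and let $f\in\B$ with $f(w)=0$. Proposition \ref{flat} applies with $z_0=w$, $u=e^{i\theta}$, any $\kappa>0$, and $I$ the set of all sufficiently large integers.

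The sequence $\re(\omega e^{in\theta})$ is periodic, and is nonzero outside some residue class $k$ modulo $b$. Take $\kappa$ less than its smallest nonzero modulus. Then the coefficients $a_n$ with $n\not\equiv k\pmod b$ are eventually periodic and eventually nonzero. Taking the imaginary part of $e^{-ik\theta}f(w)=0$ shows that $|w|$ is a zero of
$$\sum_{n=0}^{\infty}a_n\sin((n-k)\theta)\,x^n.$$
This series is nonzero and belongs to a countable family that does not depend on $w$. So $K$ is countable, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{lower theorem}}
We use two standard facts about continua (see \cite{Nad}). A continuum that meets both boundary circles of a closed annulus has a subcontinuum in the annulus that meets both circles. Also, each point of a continuum of diameter $r$ lies in subcontinua of every diameter in $(0,r]$.

By symmetry, and after passing to a subcontinuum, we may assume that $K$ lies in the upper half-plane. By Lemma \ref{irrational}, choose $z_0\in K$ whose argument $\theta$ is an irrational multiple of $\pi$. Let $\kappa:=1/100$, and let $L$ be given by Proposition \ref{flat}. Let $q\geq2^{20}$ be a multiple of $400$, sufficiently large in terms of $z_0$ and $L$. Choose $\delta\in(0,1/2)$ so that
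\begin{equation}\label{delta}
(1-\delta)\Big(1+\frac{1}{2q^2}\Big)^{1/100}>1.
\end{equation}
Finally, let $K_0\subseteq K$ be a continuum containing $z_0$, whose diameter $r_0$ is sufficiently small in terms of all these choices.

\smallskip
\noindent\emph{Construction of a measure.}
Let $E$ be a continuum of diameter $r$, and choose $a,b\in E$ with $|a-b|=r$. Call $E$ \emph{straight} if
$$|a-x|+|x-b|\leq(1+q^{-2})r\quad\textrm{for all }x\in E,$$
and \emph{bent} otherwise. If $E$ is straight, associate with it the disc of radius $r$ about $a$. If $E$ is bent, choose $x\in E$ that violates the inequality, and associate with $E$ the three mutually externally tangent discs centred at $a$, $b$ and $x$. Their radii lie in $[r/(2q^2),r]$. The sum of the radii is half the perimeter of the triangle $abx$, which is at least $(1+1/(2q^2))r$.

In either case $E$ joins the centre of each disc to its boundary. Divide each disc, of radius $\rho$ say, into $q$ concentric rings of width $\rho/q$. In the middle annulus of width $(1-\delta)\rho/q$ of each ring, choose a subcontinuum of $E$ of diameter $(1-\delta)\rho/q$. These are the \emph{children} of $E$. Their diameters lie in $[r/(4q^3),r/q]$, and distinct children are at distance at least $\delta r/(4q^3)$.

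Start from $K_0$ and repeat. The generations intersect in a Cantor set $Y\subseteq K$. Define a probability measure $\mu$ on $Y$ by dividing the mass of each continuum among its children in proportion to their diameters. For $w\in Y$, let $K_k(w)$ be the continuum of generation $k$ containing $w$, and let $r_k=r_k(w)$ be its diameter. Let $b_k(w)$ be the number of bent continua among $K_0(w),\ldots,K_{k-1}(w)$. Then
\begin{equation}\label{mass}
(4q^3)^{-k}\leq\frac{r_k}{r_0}\leq q^{-k},\qquad\mu(K_k(w))\leq\frac{r_k}{r_0}(1-\delta)^{-k}\Big(1+\frac1{2q^2}\Big)^{-b_k(w)}.
\end{equation}
By the separation of the children,
\begin{equation}\label{balls}
\mu(B(w,\rho))\leq\mu(K_k(w))\quad\textrm{whenever }\rho<\delta r_k/(4q^3).
\end{equation}
The ratios $r_k/r_{k+1}$ are bounded, and $(1-\delta)^{-k}\leq(r_0/r_k)^{1/4}$. So these estimates give
\begin{equation}\label{frostman}
\mu(B(w,\rho))=O(\rho^{3/4})
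\end{equation}
uniformly over $w\in Y$ and $\rho>0$.

\smallskip
\noindent\emph{Counting coefficients.}
Call step $k$ \emph{regular} for $w$ if $K_k(w)$ is straight and $K_{k+1}(w)$ lies in neither the first $q/400$ nor the last $q/400$ of its rings. For each $w\in Y$ fix $f\in\B$ with $f(w)=0$. The \emph{block} of step $k$ is the word formed by the coefficients $a_n$ with $r_{k+1}<|w|^n\leq r_k$. As $|w|\leq2^{-1/2}$, every block has length at most $6\log_2q+5$. So for $q$ large there are at most $q^{10}$ possible blocks.

We claim that at most $q^{1/4}$ words occur as blocks of regular steps. Suppose step $k$ is regular, and let $u$ be the direction of the chosen diameter $[a,b]$ of $K_k(w)$. This continuum projects onto $[a,b]$ and lies within $r_k/q$ of it. The projection of $w$ is at distance at least $r_k/800$ from both endpoints. Hence every point of $w+u[-r_k/800,r_k/800]$ is within $2r_k/q$ of $\partial\M$. As $r_0$ is small, Proposition \ref{flat} applies to the interval of all $n$ with
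$$\frac{2Lr_k}{q}\leq|w|^n\leq\frac{r_k}{800L}.$$
Since $r_{k+1}=(1-\delta)r_k/q$, the block has length $N\leq2\log_2q+3$, and this interval contains all its indices except $O_L(1)$ at each end.

Let $n'$ be the first index of the block. Approximate $\omega w^{n'}/|w|^{n'}$ to within $\kappa$ by a member $\omega'$ of a fixed finite subset of the unit circle. As $r_0$ is small, $|w^j/|w|^j-e^{ij\theta}|\leq\kappa$ for $0\leq j\leq N$. So, away from the ends of the block,
$$a_{n'+j}=\sgn\re(\omega'e^{ij\theta})\quad\textrm{unless}\quad|\re(\omega'e^{ij\theta})|\leq3\kappa.$$
By equidistribution there are at most $4\kappa N+O_\theta(1)$ exceptional values of $j$. Summing over $N$ and $\omega'$, the number of possible blocks is
$$O_{\theta,L}\big(3^{8\kappa\log_2q}\log q\big).$$
Since $8\kappa\log_23<0.13$, this is at most $q^{1/4}$ for $q$ large. This proves the claim.

Let $Y_k$ be the set of $w\in Y$ for which at most $k/50$ of the steps $0,\ldots,k-1$ fail to be regular. With $w\in Y_k$ associate the word formed by all $a_n$ with $|w|^n>r_k(w)$. It consists of an initial word of bounded length followed by $k$ blocks. The number of such words is
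$$O\big(2^kq^{k/4}q^{10k/50}\big)=O(q^{k/2}).$$
Suppose that $w$ and $w'$ give the same word, of length $n$, and that $f$ is the series chosen for $w$. Then $|f(w')|=O(|w'|^n)=O(q^{-k})$. By Lemma \ref{transversality} and the smallness of $r_0$, we also have $|w-w'|=O(|f(w')|)$. So $Y_k$ is covered by $O(q^{k/2})$ balls of radius $O(q^{-k})$ centred in $Y$. By (\ref{frostman}),
$$\mu(Y_k)=O(q^{-k/4}).$$

\smallskip
\noindent\emph{Conclusion.}
By the Borel--Cantelli lemma, $\mu$-almost every $w$ lies in only finitely many $Y_k$. Given $K_k(w)$, the conditional probability that it is straight and step $k$ is not regular is at most $1/200$. By the strong law of large numbers for bounded martingale differences, such steps have upper frequency at most $1/200$ almost surely. Therefore, for $\mu$-almost every $w$,
$$b_k(w)\geq k/100\quad\textrm{for all large }k.$$
By (\ref{delta}) and (\ref{mass}) there is an $s>1$, independent of $w$, such that $\mu(K_k(w))=O(r_k^s)$ for these $w$ and $k$. By (\ref{balls}), the lower local dimension of $\mu$ is at least $s$ almost everywhere. The mass distribution principle now gives $\dim_HK\geq s>1$. This proves Theorem \ref{lower theorem}. \qed

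\begin{proof}[Proof of Corollary \ref{local cor}]
Take a closed disc $\Delta\subseteq(V\cap\D)\setminus\R$ centred at a point of $\partial\M$. Its interior contains points outside $\M$. By Proposition \ref{porosity} it also contains interior points of $\M$. So $\partial\M\cap\Delta$ separates the open disc. A totally disconnected compact set cannot do this, so $\partial\M\cap\Delta$ contains a continuum. Now apply Theorems \ref{lower theorem} and \ref{upper theorem}.
\end{proof}

\begin{remark}
Both proofs use compactness, and we have not extracted numerical bounds from them. They do not determine the value of $\dim_H\partial\M$, or whether it equals the box dimension. The lower bound in Corollary \ref{local cor} depends on $V$, and we do not know whether it can be made uniform.
\end{remark}

\end{document}
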